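\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\uu}{\mathsf u}
\newcommand{\dd}{\mathsf d}
\newcommand{\cc}{\mathsf c}
\newcommand{\df}[1]{\emph{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title[Groups with indexed word problem]
{On groups whose word problem is an indexed language}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finitely generated group whose word problem is accepted by a deterministic
nested stack automaton is virtually free. If the automaton is
nondeterministic, every finitely generated amenable subgroup is still
virtually cyclic. In particular the word problem of $\Z^2$ is not indexed.
\end{abstract}

\maketitle

\section{Introduction.}

\noindent
The word problem of a finitely generated group is the set of words in its
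generators which represent the identity. Since it is a formal language, one
may try to read off the structure of the group from the kind of machine needed
to accept it. The model for such results is the theorem of Muller and
Schupp~\cite{MS} that pushdown automata accept the word problems of the
virtually free groups and of no others. One step above pushdown automata are
Aho's nested stack automata~\cite{A2}, which accept the indexed
languages~\cite{A1}. It is a long-standing question whether they accept any
further word problems.

Gilman and Shapiro~\cite{GS} proved that they do not, provided that the group
is accessible and that the automaton is deterministic, has limited erasing,
and accepts by final state and empty stack. We show that determinism alone is
enough. Throughout, groups are finitely generated.

\begin{theorem}\label{det}
If the word problem of $G$ is accepted by a deterministic nested stack
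automaton, either by final state or by final state and empty stack, then $G$
is virtually free.
\end{theorem}

For nondeterministic automata the test case has been $\Z^2$; see~\cite{GKS}.

\begin{theorem}\label{plane}
The word problem of $\Z^2$ is not indexed.
\end{theorem}

This was conjectured by Elder~\cite{El}. It is equivalent to Marsh's conjecture
of 1985, recorded in~\cite{Ga}, that the language MIX of words with equally many
$a$'s, $b$'s and $c$'s is not indexed. It also implies the Kanazawa--Salvati
conjecture that MIX is not a well-nested multiple context-free language.
Kanazawa and Salvati~\cite{KS} had proved that MIX is not a tree-adjoining
language, and Salvati~\cite{Sa} that it is multiple context-free. The closest
earlier result is that of Yuyama~\cite{Y}, who proved that the word problem of
$\Z^3$ is not a well-nested multiple context-free language. He lists both
conjectures as open.

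With Theorem~\ref{plane} in hand we answer the general question for amenable
groups.

\begin{theorem}\label{amenable}
If $G$ has indexed word problem, then every finitely generated amenable
subgroup of $G$ is virtually cyclic. Thus an amenable group has indexed word
problem if and only if it is virtually free.
\end{theorem}

For example, the word problem is not indexed for lamplighter groups,
Baumslag--Solitar groups, groups of intermediate growth, Thompson's group $F$,
or $SL_3(\Z)$. We do not settle the question in full. A counterexample would
have to be nonamenable, contain no $\Z^2$, and require a nondeterministic
automaton. In particular the nondeterministic question remains open for closed
hyperbolic surface groups.

Several ideas below come from earlier work. Separating the Cayley diagram by
the finitely many configurations with a given memory is the idea
of~\cite{GS}, and the use of triangulated loops is from~\cite{MS}. Our pieces of
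derivation trees are close to those in Gilman's shrinking lemma~\cite{Gi}, and
Lemma~\ref{blocks} is related to the affine invariants studied in~\cite{CZ}.
Lemma~\ref{wild} is a quantitative relative of the theorem of Bishop, Elder,
Evetts, Gallot and Levine~\cite{B+} that the word problem of $\Z$ is not EDT0L,
which is also the theorem to which Yuyama reduces his result.

\section{Preliminaries.}

\noindent
Let $\Sigma$ be a finite generating alphabet for $G$, closed under formal
inverses. A word $w$ has a \df{value} $\overline w\in G$ and labels a path from
$1$ in the Cayley diagram. An \df{interval} of $w$ is an occurrence of a factor,
possibly empty. Let $p_n(g)$ be the probability that a uniformly random word of
length $n$ has value $g$. We quote three results.

\begin{theorem}\label{quoted}\leavevmode
\begin{enumerate}
\item A finitely presented group is virtually free or has a finitely generated
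one-ended subgroup \textup{(\cite{D} and \cite[Lemma 2.2]{GS})}.
\item If $G$ is amenable, then $\limsup p_n(1)^{1/n}=1$ \textup{\cite{Ke}}.
\item If $G$ is not virtually nilpotent, then $\max_g p_n(g)=O(n^{-d})$ for
every $d$ \textup{(\cite{Gr} and \cite[Chapter VI]{VSC})}.
\end{enumerate}
\end{theorem}

The next lemma is well known in other forms; compare~\cite{TW}.

\begin{lemma}\label{detour}
There are functions $f$ and $\Delta$, depending on the Cayley diagram, such
that the following hold for every set $Y$ of at most $k$ vertices.
\begin{enumerate}
\item If $d(g,h)\le l$ and some path from $g$ to $h$ avoids $Y$, then one of
length at most $f(k,l)$ does.
\item If $Y$ is minimal among sets separating two given vertices outside it,
then its diameter is at most $\Delta(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By translation it suffices to prove (1) for fixed $g,h$. For each finite set
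$Z$ which can be avoided, fix a path from $g$ to $h$ avoiding it. Start with
$Z=\emptyset$, and as long as the path for $Z$ meets $Y$, add a common vertex
to $Z$. This stops within $k$ steps. Each step has finitely many possible
outcomes, so only finitely many paths arise as $Y$ varies.

In (2), each $y\in Y$ has neighbors $g,h$ in the components of the two given
vertices in the complement of $Y$. For $y'\in Y$, minimality and (1) give a
path of length at most $f(k,2)$ from $g$ to $h$ avoiding $Y\setminus\{y'\}$. It
must pass through $y'$, so $d(y,y')\le f(k,2)+1$.
\end{proof}

\section{Machines and grammars.}

\noindent
An \df{indexed grammar} has finite sets of nonterminals and of indices, and a
start symbol. In a derivation each nonterminal $A$ carries a \df{stack} $\si$
of indices, with the top written first. By~\cite{A1} we may assume that every
rule acts in one of the ways
\[
A\si\to B\si\,C\si,\qquad A\si\to a,\qquad A\si\to Bf\si,\qquad Af\si\to B\si ,
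\]
where $a\in\Sigma\cup\{\e\}$. The last two are \df{pushes} and \df{pops}. Our
derivation trees are always complete, and begin with the start symbol and
empty stack. A node has a label $A$, a stack $\si$, a \df{height} $|\si|$, and a
rule applied at it, and it spans an interval of the derived word. Indexed
languages are closed under inverse homomorphisms~\cite{A1}. Hence having
indexed word problem is independent of the generators and passes to finitely
generated subgroups.

We use the nested stack automata of~\cite{GS}. The memory is a finite rooted
tree with labeled edges, together with a pointer on the path from the root to
the most recently created vertex. The \df{current symbol} is the label of the
edge into the pointer, or $\bot$ at the root. The operation $P_x$ attaches a
new leaf to the pointer by an edge labeled $x$ and moves there. The other
operations require the current symbol to be $x$. The operation $Q_x$ deletes
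the pointer vertex, which must be a leaf, and moves to its parent; $D_x$ moves
to the parent; and $U_x$ moves to the latest child.

An automaton is a finite directed graph of states with edges labeled $(m,a)$,
where $m$ is an operation or the identity $1$, and $a\in\Sigma\cup\{\e\}$ is
the input read. A \df{computation} is a path from the initial state whose
operations can be applied in turn to the one-vertex tree $T_0$. It is
\df{successful} if it ends in a final state with memory $T_0$. The automaton is
\df{deterministic} if for every state, memory and letter $a$, at most one
applicable edge reads $a$ or $\e$.

If a deterministic automaton accepts a word problem, then every word $u$ is
read by a unique shortest computation $\pi(u)$, and the following holds.
\begin{enumerate}
\item[($*$)] Each $\pi(u)$ is an initial segment of $\pi(uv)$. If
$\overline u=1$, then $\pi(u)$ extends to a successful computation without
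further input.
\end{enumerate}
If acceptance is by final state alone, adjoin a new state, which is entered
from the old final states by edges $(1,\e)$, carries loops $(U_x,\e)$ and
$(Q_x,\e)$, and is the only final state. Then ($*$) holds with the original
$\pi$. We use determinism only through ($*$).

Regard the $P$ and $D$ moves of a computation as opening brackets and the $Q$
and $U$ moves as closing brackets. By induction, the memory is always what it
was just after the last bracket still open, or $T_0$ if there is none. After a
$P$ the pointer is at a leaf, and after a $D$ it is not. So $Q$ closes $P$ and
$U$ closes $D$, and a closing move restores the memory, pointer included, to
what it was just before the opening move. A successful computation closes all
its brackets. We call a $D$ move a \df{descent}.

\begin{lemma}\label{convert}
The language of a nested stack automaton has an indexed grammar in which each
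successful computation gives a derivation tree with the following property.
Every pop node spans the input read from some descent to its closing move,
inclusive.
\end{lemma}

\begin{proof}
Take nonterminals $[p,x,q]$, where $p,q$ are states and $x$ is a memory symbol
or $\bot$. Take the rules $[p,x,p]\to\e$ and $[p,x,q]\to[p,x,r][r,x,q]$, and
the rule $[p,x,q]\to a$ for each edge $(1,a)$ from $p$ to $q$. Add
\[
[p,y,q]\si\to a\,\bigl([p',x,q']y\si\bigr)\,b,\qquad
[p,x,q]y\si\to a\,\bigl([p',y,q']\si\bigr)\,b .
\]
The first is for edges $(P_x,a)$ from $p$ to $p'$ and $(Q_x,b)$ from $q'$ to
$q$, and the second is for edges $(D_x,a)$ and $(U_y,b)$ in the same positions.
By induction, $[p,x,q]\si$ derives exactly the words read along well-bracketed
paths from $p$ to $q$ which can be executed when the symbols from the pointer
to the root spell $x\si$. Let the start symbol produce $[q_0,\bot,q]$, for
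$q_0$ initial and $q$ final. Finally break the rules into ones of the four
standard forms, performing each pop first.
\end{proof}

\section{Group languages.}

\noindent
Fix an indexed grammar for the word problem of $G$. Call $A\si$ \df{useful} if
it occurs in some derivation tree. All words derived from a useful $A\si$ can
be put in the same context, so they have the same value, which we denote by
$[A\si]$. For a node $\nu$ we write $[\nu]$. The \df{type} of $\si$ is the set
of $A$ for which $A\si$ is useful, and $\si\sim\si'$ means that the types are
equal.

Let $P$ be a connected set of nodes of a derivation tree. Its \df{root} is its
top node, and its \df{exits} are the children of its nodes which lie outside
it. The root and exits are its \df{sides}. We call $P$ a \df{piece} with stack
$\si$ if all its sides have stack $\si$ and all its nodes have height at least
$|\si|$. The whole tree is a piece. Every node which is not a pop is the root
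of a largest piece, and the exits of that piece are pops.

\begin{lemma}\label{transplant}
Let $P$ be a piece with stack $\si$, and let $\si'\sim\si$. Replace the bottom
segment $\si$ by $\si'$ in the stacks of all nodes and exits $\nu$ of $P$. The
results are useful. Their values $[\nu]'$ are obtained from the word spanned by
$\nu$ by replacing the interval of each exit $e$ below $\nu$ with $[e]'$.
Moreover $\rho\si\sim\rho\si'$ for every $\rho$.
\end{lemma}

\begin{proof}
No rule applied in $P$ inspects $\si$, and the new sides are useful. So we may
graft the altered piece into a derivation tree containing its new root, and
complete it below its exits. For the last assertion let $\rho$ be nonempty. A
node with stack $\rho\si$ lies in the largest piece rooted at its nearest
ancestor of height $|\si|$, and we apply the first assertion to that piece.
\end{proof}

An \df{atom} is a piece consisting of a single node, or of a push followed at
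once by a pop. It has at most three sides and produces at most one letter.

\begin{lemma}\label{split}
A piece $P$ with stack $\si$ which is not an atom has one of two forms.
\begin{enumerate}
\item[(a)] It is the disjoint union of pieces $P_1,P_2$ with stack $\si$, and
the root of $P_2$ is an exit of $P_1$.
\item[(b)] It consists of a piece $P'$ with stack $f\si$, a push just above
$P'$, and the exits of $P'$, which are pops. The sides of $P$ and $P'$ then
correspond and span the same intervals.
\end{enumerate}
\end{lemma}

\begin{proof}
If a node of $P$ other than the root has height $|\si|$, cut there. Otherwise
the root is a push and the parents of the exits are pops. Remove these nodes.
\end{proof}

\section{Proof of Theorem~\ref{plane}}

\noindent
We construct a loop shaped like a rectangle. Its right side oscillates
horizontally, and each of its rightward steps oscillates vertically on a much
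smaller scale. The small oscillations force every cut made by the grammar to be
nearly vertical, and the large ones cannot be taken apart by such cuts. Both
facts come from one lemma.

Given positive integers $n_1,\dots,n_J$, put
\[
W_0=\cc,\qquad W_j=(W_{j-1}\uu)^{n_j}\dd^{\,n_j},\qquad W=W_J .
\]
The displayed letters $\uu,\dd$ have \df{level} $j$, and $\dd^{\,n_j}$ is a
\df{drop} of level $j$. Suppose $r$ nonoverlapping copies of $W$ are laid along
a real interval $I$, each letter occupying a segment. A \df{profile} is a
continuous function $h$ on $I$ which is linear on each letter, changes by
$1,-1,0$ on $\uu,\dd,\cc$ respectively, and has total variation at most $r$
outside the copies. For a finite union of intervals $E$, let $h(E)$ be the sum
of the increments of $h$. Let $c(E)$ be the number of letters $\cc$ in $E$,
counting partial letters fractionally. We ignore finite sets of points.

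\begin{lemma}\label{wild}
For every integer $m\ge1$ and every $\varepsilon>0$ there is a word $W$ with
the following property. Let $h$ be a profile with $r\ge1/\varepsilon$. Let
$E_0\subset\dots\subset E_T$ be unions of at most $m$ intervals with
$|h(E_t)|\le m$ and $c(E_{t+1}\setminus E_t)\ge1$. Then $T<\varepsilon\,c(I)$.
\end{lemma}

\begin{proof}
Put $J=2m+1$ and $K_J=4/\varepsilon$, and then $L_j=K_j+4m$ and
$K_{j-1}=6L_j$. Choose integers $s_1,n_1,s_2,n_2,\dots$ in turn so that
\[
s_j>4m(1+n_1+\dots+n_{j-1})+K_j,\qquad n_j>4L_j+2(L_j+1)s_j .
\]
The word $W_j$ contains $N_j=n_1\cdots n_j$ letters $\cc$. The set
$F=E_t\setminus E_s$ added during a time interval $[s,t]$ is a union of at most
$2m$ intervals, and $|h(F)|\le2m$. Define the \df{$j$-cost} of $[s,t]$ to be
$c(F)/N_j$ plus the variation of $h$ on the part of $F$ outside the copies of
$W_j$.

Suppose $T\ge\varepsilon rN_J$. We find time intervals
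$S_J\supset\dots\supset S_0$ such that $S_j$ has length $N_j$ and $j$-cost at
most $K_j$, and such that for each $i>j$ some drop of level $i$ is partly but
not wholly covered by $E_t$ for all $t\in S_j$. This is a contradiction, since
for $t\in S_0$ the set $E_t$ would have $J>2m$ endpoints.

There are at least $\varepsilon r/2$ nonoverlapping time intervals of length
$N_J$, and their total $J$-cost is at most $2r$. This gives $S_J$. Given $S_j$,
cut it into $n_j$ \df{periods} of length $N_{j-1}$. The set added during $S_j$
meets at most $L_j$ copies of $W_j$, so the $(j-1)$-cost of $S_j$ is at most
$n_jK_j+2n_jL_j\le3n_jL_j$. Hence at least half the periods have $(j-1)$-cost
at most $K_{j-1}$.

Let $F$ be the set added during $s_j$ consecutive periods. It meets at least
$s_j$ copies of $W_{j-1}$, so it contains at least $s_j-2m$ letters $\uu$ of
level $j$. The copies of $W_{j-1}$ contribute at least
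$-4m(n_1+\dots+n_{j-1})$ to $h(F)$, and the part outside the copies of $W_j$
contributes at least $-K_j$. Since $h(F)\le2m$, the set $F$ must contain part
of a drop of level $j$.

At most $L_j$ such drops are touched during $S_j$. For each of them consider
the span from the first to the last period which touches it. The periods
outside all spans form at most $L_j+1$ runs, each shorter than $s_j$. So all
but $2L_j+(L_j+1)s_j<n_j/2$ periods lie strictly inside a span. One of these
has $(j-1)$-cost at most $K_{j-1}$, and we take it for $S_{j-1}$.
\end{proof}

Now suppose that $\Z^2$, with its standard generators, has indexed word
problem. Regard a derived word as a circle. Each side of a piece cuts off an
arc, which we call a \df{hole}. For an exit this is its interval, and for the
root it is the complement of its interval. The holes of a piece do not overlap.
The \df{vector} of a hole is the displacement along it.

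\begin{lemma}\label{blocks}
There is an integer $k\ge1$ such that the holes of any piece have at most $k$
different vectors, and can be partitioned into blocks of at most $k$ holes
whose vectors have a sum of norm at most $k$.
\end{lemma}

\begin{proof}
The vectors are among the $\pm[A\si]$, where $\si$ is the stack of the piece.
For a type $\tau$, consider the pairs
$(\mu,\mu')\in\mathbb N^\tau\times\mathbb N^\tau$ for which
$\sum_A(\mu_A-\mu'_A)[A\si]$ is the same for all $\si$ of type $\tau$. If one
such pair is coordinatewise at most another, their difference is again such a
pair. So each is a sum of minimal nonzero ones, and by Dickson's lemma these
are finite in number. By Lemma~\ref{transplant}, counting the labels of the
exits and of the root of a piece gives such a pair.
\end{proof}

A \df{chain} is a sequence of pieces $P_0,P_1,\dots$ which begins with the
whole tree and proceeds by Lemma~\ref{split}. A step of kind (b) does not
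change the holes. In a step of kind (a) the cut divides the circle into two
arcs. We keep one piece and discard the other, and we may choose either arc to
be the \df{new hole} $\omega$ of the piece we keep. The holes of the discarded
piece are the complement of $\omega$ and the old holes which $\omega$ absorbs.

\subsection*{The loop}
Put $m=(k+1)(k+2)+1$ and $r=10km$, and take $W$ from Lemma~\ref{wild} for $m$
and $\varepsilon=1/r$. Read $\uu,\dd,\cc$ as unit steps right, left and up. The
path $\uu^2W^r\dd^2$ runs from the origin to a point $(0,\ell)$ with
$\ell\ge r$. Close it by a straight side $V$ to obtain a polygon $\Pi$,
parametrized by arc length on $I=[0,\Lambda]$. Its \df{edges} are $V$ and the
unit steps. Let $U$ be the part labeled $W^r$. The first coordinate is $0$ on
$V$ and at least $2$ on $U$.

We perturb $\Pi$ by at most $\delta_0=1/(10k\Lambda)$ to a curve $\gamma$ with
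the same parameter. On each edge which does not point right, add
$\delta_0s(1-s)$ times a unit normal, where $s$ runs linearly from $0$ to $1$.
We call these edges \df{curved}. On a curved edge, a nontrivial subinterval is
determined by the increment of $\gamma$ along it.

For the rightward edges put $m'=(k+1)^2\Lambda+1$, and take $W'$ from
Lemma~\ref{wild} for $m'$ and $\varepsilon'=1/(10\Lambda)$. Choose $\kappa>0$
so that $\kappa$ times the greatest height reached by $W'$ is at most
$\delta_0$. Choose an integer $r'\ge\max(10\Lambda,2\Lambda/\kappa)$. Fill each
rightward edge with $r'$ copies of $W'$, in such a way that all letters $\cc$
have one length $\alpha$, and all other letters on all these edges have total
length at most $1/10$. Displace each point upward by $\kappa$ times its height
in its copy of $W'$.

Write $x,y$ for the coordinates of $\gamma$, and $c'$ for the count of letters
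$\cc$ in the copies of $W'$. Then $y/\kappa$ is a profile for these copies,
$\alpha\le1/10$, and $\alpha c'(I)\le\Lambda$. The positive variation of $x$
outside the letters counted by $c'$ is at most $1/10+\Lambda\delta_0\le1/5$.

Put $\theta=\min(\alpha,\kappa)/((k+1)m')$. Choose $\delta>0$ so that $\gamma$
moves by at most $\theta$ along any parameter arc shorter than $\delta$, and
put $\eta=\min(\theta,\delta/2k,\delta_0)$.

For large $N$, approximate $N\gamma$ by a closed lattice path $w$ with vertices
$v_i$. Assign parameters $0=t_0\le\dots\le t_n=\Lambda$ to them so that
$t_{i+1}-t_i\le1/N$ and $v_i/N=\gamma(t_i)+O(1/N)$. Fix a derivation tree for
$w$, and regard holes as parameter arcs. The vector of a hole $\omega$, divided
by $N$, is $(x(\omega),y(\omega))+O(1/N)$. If $N$ is large enough, the
following hold in every piece, for $\lambda\in\{x,y\}$ and $\zeta\ge\eta$.
\begin{enumerate}
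\item[(B1)] If at most $p$ holes have $\lambda<-\zeta$, then at most $kp$ holes
have $\lambda>k\zeta$.
\item[(B2)] If all holes outside a set of at most $p$ holes have
$|\lambda|\le\zeta$, then the sum of $\lambda$ over that set has absolute value
at most $kp\zeta$.
\item[(B3)] A curved edge contains at most $k$ holes of length at least $\eta$.
\end{enumerate}
Indeed $\lambda$ sums to at most $\eta$ in absolute value over each block of
Lemma~\ref{blocks}. So a block containing a hole with $\lambda>k\zeta$ also
contains one with $\lambda<-\zeta$, which gives (B1). For (B2), add up the
blocks which meet the given set. For (B3), compactness shows that
nonoverlapping subintervals of a curved edge of length at least $\eta$ have
increments a definite distance apart. For large $N$ such holes therefore have
different vectors.

\begin{lemma}\label{vertical}
Every hole $\omega$ of a piece in a chain has $|x(\omega)|\le1/2$.
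\end{lemma}

\begin{proof}
Call a hole \df{long} if its length is at least $\delta$. In any piece, at most
$\Lambda$ holes have a vertex of $\Pi$ in their interior. By (B3), at most
$k\Lambda$ holes of length at least $\eta$ lie in curved edges. These
$(k+1)\Lambda$ holes include all those with $x<-\delta/2k$. A long hole in a
rightward edge has $x\ge\delta$, so by (B1) there are at most $k(k+1)\Lambda$ of
those. Hence there are fewer than $m'$ long holes.

Given a chain, let $E_t$ be the union of the long holes of $P_t$. These sets
increase, each is a union of at most $m'$ intervals of $I$, and
$|y(E_t)|\le km'\theta\le\kappa$ by (B2). Let $\Phi_t$ be the sum of
$\max(x(\omega),0)$ over the long holes of $P_t$.

We bound the growth of $\Phi$ in two ways. First, for $s<t$ the difference
$\Phi_t-\Phi_s$ is at most the positive variation of $x$ on
$E_t\setminus E_s$. Second, $\Phi_{t+1}-\Phi_t\le\alpha$. To see this, apply
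(B2) to the discarded piece. It shows that if $\omega$ is the new hole, then
$x(\omega)$ differs from the sum of $x$ over the absorbed long holes by at most
$km'\theta+\theta\le\alpha$.

Divide the chain into groups of steps, ending a group as soon as it has added
at least $1$ to $c'(E_t)$. By Lemma~\ref{wild}, the number $T$ of complete
groups is less than $\varepsilon'c'(I)$. Use the second bound for the last step
of each complete group, and the first bound for the remaining stretches. This
gives
\[
\Phi_t\le 2\alpha T+\alpha+\tfrac15\le\tfrac15+\tfrac1{10}+\tfrac15=\tfrac12 .
\]
So every hole has $x\le1/2$. The complement of a new hole is a hole in another
chain, so also $x\ge-1/2$.
\end{proof}

It follows that the first coordinate of $\Pi$ changes by at most $1$ along any
hole. In particular no cut joins a point of $V$ to a point of $U$.

Now call a hole \df{tall} if the second coordinate of $\Pi$ has variation at
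least $1$ on it, and let $c$ count the letters $\cc$ of $U$. A hole which is
not tall has $|y|\le2$. A hole $\omega$ which does not overlap $V$ has
$|y(\omega)-c(\omega)|\le2\delta_0$. At most two holes of a piece have an end
of $V$ in their interior, and at most $k$ holes of length at least $\eta$ lie
in $V$. So at most $k+2$ holes have $y<-2\delta_0$. Since
$1-2\delta_0>2k\delta_0$, it follows from (B1) that at most $k(k+2)$ tall holes
avoid $V$. Hence every piece has fewer than $m$ tall holes.

Choose a chain as follows, and let $E_t$ be the union of the tall holes of
$P_t$. If a cut has an end on $V$, it has no end on $U$, and we take the arc
which misses $U$ as the new hole. Then $c(E_t)$ does not change. Otherwise we
take the arc $\omega$ which misses $V$. Its complement is tall, so (B2) for the
discarded piece shows that $y(\omega)$ differs from the sum of $y$ over the
absorbed tall holes by at most $2km$. Hence $c(E_t)$ grows by at most
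$2km+2\delta_0m\le3km$.

The chain begins with $E_0$ empty. It ends at an atom, where
$c(E_t)\ge\ell-4$. Grouping the steps as before gives at least
$(\ell-5)/4km\ge\ell/10km$ complete groups. But the first coordinate $h$ of
$\Pi$ is a profile for the $r$ copies of $W$, each $E_t$ is a union of at most
$m$ intervals, and $|h(E_t)|\le m$. This contradicts Lemma~\ref{wild}.
\qed

\section{Proof of Theorem~\ref{amenable}}

\noindent
A virtually nilpotent group which is not virtually cyclic contains $\Z^2$. By
Theorems~\ref{plane} and~\ref{quoted}(2), it therefore suffices to prove the
following: if $G$ has indexed word problem and is not virtually nilpotent, then
$p_n(1)$ decays exponentially. We shall show that a word with a derivation tree
satisfies linearly many improbable conditions, each of which is cheap to
describe.

Call a set of nodes with a common stack $\si$ \df{tied} if, as $\si'$ ranges
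over the stacks of the type of $\si$, the value $[A\si']$ of the label of each
member is a function of the values of the labels of the other members. The
functions involved depend only on the type and the labels. The sides of an atom
are tied, and there are three ways to make new tied sets.
\begin{enumerate}
\item[(T1)] If tied sets $X,Y$ have exactly one node $e$ in common, then
$(X\cup Y)\setminus\{e\}$ is tied. For the values on $Y\setminus\{e\}$ determine
the value at $e$, and so do those on $X\setminus\{e\}$.
\item[(T2)] If four members of a tied set have the same label, then two of them
form a tied set, and the remaining members also form a tied set.
\item[(T3)] Suppose each member of a tied set is a pop or the child of a push.
Replacing the former by their children and the latter by their parents gives a
tied set. This follows from the last assertion of Lemma~\ref{transplant}.
\end{enumerate}

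Fix a derivation tree of a word $w$. We use two kinds of \df{items}. Each is a
list of nonoverlapping intervals of $w$, called its \df{parts}, and we also
regard it as a set of letters of $w$. A \df{bundle} is a nonempty tied set of
pairwise incomparable nodes, and its parts are their intervals. A \df{frame} is
a pair $(P,X)$, where $P$ is a piece and $X$ is a set of exits which together
with the root is tied. Its parts are the $|X|+1$ intervals left when those of
$X$ are removed from that of the root.

We arrange items in a tree. First we assign to each piece $P$ a frame
$(P,X(P))$ such that no label occurs more than three times in $X(P)$, using
induction and Lemma~\ref{split}.
\begin{enumerate}
\item If $P$ is an atom, then $X(P)$ consists of all its exits, and the frame is
a leaf.
\item In case (b), $X(P)$ corresponds to $X(P')$, and the frame has the single
child $(P',X(P'))$.
\item In case (a), let $e$ be the root of $P_2$. If $e\notin X(P_1)$, put
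$X(P)=X(P_1)$. The frame has the single child $(P_1,X(P_1))$.
\item If instead $e\in X(P_1)$, put $X=(X(P_1)\setminus\{e\})\cup X(P_2)$. The
frame $(P,X)$ has the two children $(P_i,X(P_i))$. While some label occurs four
times in $X$, remove two of its occurrences. Each removal gives a new frame,
whose children are the previous frame and the bundle of the two removed nodes.
The final set is $X(P)$.
\end{enumerate}
The children of a bundle $Y$ are given by the first of these rules which
applies.
\begin{enumerate}
\setcounter{enumi}{4}
\item If some label occurs four times, split $Y$ into two bundles by (T2).
\item If all members are pops, pass to the bundle of their children.
\item Choose $\nu\in Y$ which is not a pop, and let $P$ be the largest piece
with root $\nu$. The children are $(P,X(P))$ and, unless it is empty, the bundle
$(Y\setminus\{\nu\})\cup X(P)$.
\end{enumerate}

Start with the frame of the whole derivation tree, whose only part is $w$. The
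rules pass to smaller pieces, smaller bundles or lower nodes, so we obtain a
finite tree of items. Let $k$ be one more than six times the number of
nonterminals. The following facts are immediate by induction. Every item has at
most $k$ parts. The parts of an item which is not a leaf are concatenations of
the parts of its children, each used once. A leaf has at most one letter. Every
frame other than a leaf has a frame among its children. Finally,
\begin{enumerate}
\item[($\dagger$)] for a frame $(P,X)$, the interval of each exit of $P$ outside
$X$ is contained in a bundle descending from that frame.
\end{enumerate}

\begin{lemma}\label{relation}
There is a constant $C$ with the following property. Let $E$ be an item, let
$E'$ be a descendant of $E$ or the empty set, and suppose $D=E\setminus E'$ has
$m\ge5$ letters. Then $D$ contains an interval $J$ of length at least $m/C$
whose value is a function $\phi$ of the letters of $E\setminus J$. The pair
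$(J,\phi)$ comes from a list of at most $m^C$ pairs, which depends only on the
grammar and the positions of the parts of $E$ and $E'$.
\end{lemma}

\begin{proof}
Suppose first that some bundle $Y$, equal to or descending from $E$, has at
least $m/10k$ letters in $D$. Either $Y\subseteq D$ or $Y$ is an ancestor of
$E'$. So each end of a nonempty part of $Y$ is an end of a letter of $D$ or of a
part of $E'$. Some part of $Y$ contains an interval $J\subseteq D$ of length at
least $m/20k^2$. As $Y$ is tied, the value of that part is a function of the
values of the other parts, and we can solve for the value of $J$. To specify
$(J,\phi)$ we need only the type, the labels, and boundedly many positions from
a set of size $O(m)$.

Now suppose there is no such bundle, so that $E$ is a frame. We claim that
there are frames $F=(P,X)$ and $F'=(P',X')$, equal to or descending from $E$,
such that $F'$ descends from $F$ through frames only, and $D'=F\setminus F'$ is
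a subset of $D$ with at least $m/4$ letters. Any frame has a leaf descending
from it through frames, which settles the case $E'=\emptyset$. If the path from
$E$ to $E'$ consists of frames, take its ends. Otherwise let $Y$ be the first
bundle on this path. Its parent $F_1$ and its sibling $F_2$ are frames, and $D$
is the disjoint union of $E\setminus F_1$, $F_2$ and $Y\setminus E'$. The last
set has fewer than $m/10$ letters. So we may take either $E$ and $F_1$, or $F_2$
and a leaf. This proves the claim. Note that $P'\subseteq P$.

Let $\si$ be the stack of $P$. Let $Z$ be the set of exits of $P$ outside $X$
whose intervals are empty or lie in $D'$. By ($\dagger$) each spans fewer than
$m/10k$ letters. Choose one representative in $Z$ of each label occurring
there. Then choose $\si'\sim\si$ which gives these labels the same values as
$\si$ does, by a fixed rule depending only on the type, the labels and these
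values. In the notation of Lemma~\ref{transplant}, $[z]'=[z]$ for all $z\in Z$.

Let $\nu,\nu'$ be the roots of $P,P'$. An exit of $P$ which lies at or below a
member of $X'$, or does not lie below $\nu'$, belongs to $X\cup Z$. Hence by
Lemma~\ref{transplant}, each $[e]'$ with $e\in X'$ is a product of values of
intervals in $D'$ and elements $[x]'$ with $x\in X$. Likewise $[\nu]'$ is a
product of such factors and one factor $[\nu']'$, and we solve this equation for
$[\nu']'$. The intervals in all these products number at most $2k$, and they
partition $D'$.

The representatives cover fewer than $m/10$ letters. So one of these intervals
contains an interval $J$ of length at least $m/30k$ which misses all the
representatives. The elements $[\nu]'$ and $[x]'$ are determined by $\si'$, and
hence by letters of $D$ outside $J$. The value of $J$ occurs exactly once in the
expression for one member of the tied set $\{\nu'\}\cup X'$, and it does not
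occur in the others. The primed value of that member is a function of the primed
values of the others, so we can solve for the value of $J$. Again $(J,\phi)$ is
specified by a bounded amount of data and boundedly many positions in $D$.
\end{proof}

Fix $M\ge5$, and let $w$ have length $n\ge M$. The items with at least $M$
letters form a subtree, say with $q_0$ leaves. Each of these leaves has fewer
than $2M$ letters. The subtree is the disjoint union of $2q_0-1$ unbranched
paths, and each step along such a path loses fewer than $M$ letters. Cut each
path into segments, from an item $E$ to an item $E'$, so that
$M\le|E\setminus E'|<2M$ for all but the last segment, which loses fewer than
$M$ letters.

Call these sets $E\setminus E'$, together with the $q_0$ leaves, \df{cells}. A
cell is \df{full} if it has at least $M$ letters. If $q$ cells are full, there
are at most $3q$ cells in all. They partition $w$, so $q\ge n/6M$.

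A cell $E\setminus E'$ consists of at most $2k$ intervals, and the parts of $E$
are concatenations of these and the parts of $E'$. Thus the cells are the leaves
of a binary tree whose other vertices are items. Record the shape of this tree,
the pattern of concatenation at each vertex, and the lengths of the intervals in
each cell. This determines all their positions in $w$. Record also a pair
$(J,\phi)$ from Lemma~\ref{relation} for each full cell. The number of possible
records with $q$ full cells is at most $M^{C'q}$, where $C'$ depends only on the
grammar.

Fix a record, and let $w$ be a random word of length $n$. Reveal all letters
outside the intervals $J$. Then reveal these intervals one at a time, from the
bottom of the tree upward. When an interval is revealed, the value prescribed
for it by $\phi$ is already known. So $w$ fits the record with probability at
most $\beta^q$, where $\beta$ is the supremum of $p_l(g)$ over all $g$ and all
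$l\ge M/C$. By Theorem~\ref{quoted}(3) we can choose $M$ so that
$M^{C'}\beta\le1/2$. Every word of length $n$ with value $1$ fits some record,
and therefore
\[
p_n(1)\le\sum_{q\ge n/6M}2^{-q}\le 2^{1-n/6M}.
\]
This proves the first assertion of the theorem. The second follows, because an
amenable virtually free group is virtually cyclic, and virtually free groups
have context-free word problem.
\qed

\section{Proof of Theorem~\ref{det}}

\noindent
Suppose the word problem of $G$ is accepted by an automaton with $k$ states
satisfying ($*$), and use the grammar of Lemma~\ref{convert}. Without limited
erasing the automaton may postpone all its erasures until the input returns to
$1$, so erasures need not give useful separating sets. We use descents instead,
and steer the input so that long descents are not closed until the end. The
first lemma says that on such an input the automaton does no better than a
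pushdown automaton.

\begin{lemma}\label{three}
For every $K$ there is an $R$ with the following property. Suppose $w$ has a
derivation tree in which every pop node spans at most $K$ letters or ends within
$K$ letters of the end of $w$. If $w=w_1w_2w_3$, then the three subpaths contain
vertices, one on each, which are pairwise within distance $R$.
\end{lemma}

\begin{proof}
We may assume $n=|w|>K$. Let $\nu_0,\dots,\nu_s$ be the path from the root to
the node producing the $(n-K)$th letter. A pop node off this path spans at most
$K$ letters.

Classify stacks $\si$ by their type and by the list of those pairs $(A,[A\si])$
for which $[A\si]$ has length at most $K$. There are finitely many classes.
Choose a representative of each, and let $R_0\ge K$ bound the lengths of all
values at the representatives. We apply Lemma~\ref{transplant} with $\si'$ the
representative of $\si$. If every exit of a piece spans at most $K$ letters, the
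value of its root is unchanged, and so has length at most $R_0$. In particular
this bound holds for all nodes off the path.

Let $l_i$ be the left end of the interval of $\nu_i$, and let $h_i$ be its
height. Call a pair $i<j$ \df{level} if $h_t\ge h_i$ for $i\le t\le j$, and
either $h_j=h_i$ or $j=s$. Then the value $g$ of $[l_i,l_j]$ has length at most
$2R_0+K+1$. For if $h_j=h_i$, the largest piece with root $\nu_i$ which omits
$\nu_j$ gives $[\nu_i]'=g\,[\nu_j]'\,\overline v$ with $|v|\le K$. If $j=s$, the
largest piece with root $\nu_i$ has no exit on the path, and
$[\nu_i]=g\overline v$ with $|v|\le K+1$.

Call these intervals, and those of the nodes off the path, \df{tame}. Every tame
interval with at least two letters splits into two shorter tame intervals. This
is clear for nodes off the path. For level pairs use induction on $j-i$. If
$j=i+1$, the interval is that of a child of $\nu_i$ off the path. If $h_t=h_i$
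for some $i<t<j$, then $(i,t)$ and $(t,j)$ are level. Otherwise $\nu_i$ is a
push, and $(i+1,j-1)$ or $(i+1,s)$ is a level pair with the same interval.

Put $a=|w_1|$ and $b=|w_1w_2|$. If $b>l_s$, then position $b$ is within $K$
letters of the end of the loop, and positions $0,b,b$ will do. If $b-a\le1$, use
$a,a,b$. Otherwise, since $[0,l_s]$ is tame, there is a minimal tame interval
containing $[a,b]$. It splits at a point between $a$ and $b$. Take that point
and the two ends of the interval.
\end{proof}

\begin{lemma}\label{follow}
For all $s$ and $\rho$ there is an $R$ with the following property. Let
$1=g_0,g_1,\dots,g_n=1$ be otherwise distinct elements with
$d(g_i,g_{i+1})\le s$. Suppose that for every set $Y$ of at most $k$ elements,
any two of the $g_i$ at distance more than $\rho$ from $Y$ are joined by a path
avoiding $Y$. Then for all $0\le a\le b\le n$ there are $i\le a\le j\le b\le l$
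with $g_i,g_j,g_l$ pairwise within distance $R$.
\end{lemma}

\begin{proof}
Two initial segments of successful computations which end with the same state
and memory read words of the same value. The move closing a descent $\delta$
restores the memory from just before $\delta$. Hence there is a set $Y_\delta$
of at most $k$ elements such that $\delta$ can be closed only when the input
read so far has its value in $Y_\delta$. Let $m$ be $k$ times the size of a ball
of radius $\rho$, and let $L=\max\bigl(s(m+1),f(k,s(m+1))\bigr)$.

We build a word $w$ in rounds, each of length at most $L$. Suppose a round
begins at $g_i$, after the input $u$. If $i\ge n-m-1$, the round is the last
one, and follows a geodesic to $g_n$. Otherwise call a descent $\delta$ which is
open in $\pi(u)$ \df{safe} if $d(g_i,Y_\delta)>\rho$. Let $Y=Y_\delta$ for the
latest safe descent $\delta$, or $Y=\emptyset$ if there is none. Some $g_j$ with
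$i<j\le i+m+1$ is at distance more than $\rho$ from $Y$. By the hypothesis and
Lemma~\ref{detour}, we can go to $g_j$ along a path of length at most $L$
avoiding $Y$.

During this round $\delta$ stays open, and hence so do all earlier open
descents. Moreover $\delta$ is safe at the start of the next round. By
induction, a descent which is ever safe is still open when the last round
begins. On the other hand, a descent which is open at the starts of $m+1$ rounds
is safe at one of them, since they start at different elements.

Extend $\pi(w)$ to a successful computation. Every descent either lasts for at
most $(m+1)L$ letters or is closed after the last round begins. So
Lemma~\ref{three} applies to $w$ with $K=(m+1)L$. Every vertex of $w$ is within
$2L$ of all the $g_i$ whose indices are passed in its round. Cutting $w$ in the
rounds which pass $a$ and $b$ gives the result.
\end{proof}

We show first that $G$ is finitely presented. Consider an isometrically embedded
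cycle through $1$ in the Cayley diagram. Suppose a set $Y$ of at most $k$
elements separates two of its vertices outside $Y$. A minimal separating subset
meets both arcs between them, at points at most $\Delta(k)$ apart. As the cycle
is isometrically embedded, one of the two vertices is within $\Delta(k)$ of $Y$.
So Lemma~\ref{follow} applies with $s=1$ and $\rho=\Delta(k)$. Dividing the
cycle into three nearly equal arcs shows that its length is at most $3R+6$. Every
longer loop splits along a shortcut into two shorter loops, so $G$ is finitely
presented.

If $G$ is not virtually free, then by Theorem~\ref{quoted}(1) it has a finitely
generated one-ended subgroup $H$. Let $s$ bound the lengths in $G$ of the
generators of $H$. Given a set $Y\subset G$ of at most $k$ elements, let $Y'$ be
the set of elements of $H$ within distance $s$ of $Y$. Its size is bounded, and a
path in the Cayley diagram of $H$ which avoids $Y'$ yields a path in that of $G$
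which avoids $Y$. Suppose $Y'$ separates two elements of $H$. By
Lemma~\ref{detour}, so does a subset of $Y'$ lying in a ball of $H$ of bounded
radius centered in $Y'$. Since $H$ is one-ended, one of the two elements lies in
that ball or in one of the finitely many finite components of its complement. It
is therefore within a bounded distance of $Y$. Thus Lemma~\ref{follow} applies,
with a single $\rho$, to all simple cycles through $1$ in the Cayley diagram of
$H$.

Take a bi-infinite geodesic through $1$ in that diagram. For any $t$, join its
two rays by a shortest path outside the ball of radius $t$. This gives a simple
cycle which goes out along one ray, along the joining path, and back along the
other ray. By Lemma~\ref{follow} these three arcs contain points pairwise within
distance $R$ in $G$. They are then within distance $R'$ in $H$, where $R'$ is
independent of $t$. The two points on opposite rays lie within $R'$ of $1$, so
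the point on the joining path lies within $2R'$ of $1$. For $t>2R'$ this is
impossible. Hence $G$ is virtually free.
\qed

\end{document}
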